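# An entropy threshold for the Pollicott–Ruelle resolvent, sharp in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dyatlov continued the resolvent of an Anosov flow, lifted to a vector bundle, to an explicit half-plane on a Hilbert space lying between $H^a$ and $H^{-b}$. With the same Sobolev regularity we reach a half-plane that contains his and is in general larger. Its boundary is given by a variational formula involving entropy. The formula extends to $L^p$ scales, and for Hölder observables it is the flow version of the Kitaev–Baladi–Tsujii bound. For every three-dimensional Anosov flow and every lift, the new boundary line is a natural boundary, so the result is optimal there.

## 1. Introduction

Let $\varphi^t=e^{tX}$ be a $C^\infty$ Anosov flow on a closed Riemannian manifold $M$ of dimension $d\ge3$, with splitting $TM=\mathbb RX\oplus E_u\oplus E_s$. We assume neither transitivity nor preservation of volume. Let $\mathbf X$ be a lift of $X$ to a smooth Hermitian bundle $\mathcal E$, meaning that $\mathbf X(\psi f)=(X\psi)f+\psi\mathbf Xf$ for scalar $\psi$. Put $U_t=e^{-t\mathbf X}$. Then $U_tf(\varphi^tx)=\mathscr T^t(x)f(x)$ for a linear cocycle $\mathscr T^t$. The resolvent
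$$R(\lambda)=\int_0^\infty e^{-\lambda t}U_t\,dt:\ C^\infty\to\mathcal D'$$
continues meromorphically to $\mathbb C$. Its poles have finite rank and are called resonances [BL, FS, DZ1, Dy]. We ask how far it continues on observables of given finite regularity.

For an ergodic invariant probability measure $\mu$ we use the following notation.

- $h_\mu$ is the entropy, and $\kappa_\mu$ is the top Lyapunov exponent of $\mathscr T^t$.
- $\chi^u_\mu$, $\bar\chi^u_\mu$ and $J^u_\mu$ are the minimum, the maximum and the sum of the Lyapunov exponents on $E_u$.
- $\chi^s_\mu$, $\bar\chi^s_\mu$ and $J^s_\mu$ are the same quantities for the absolute values of the exponents on $E_s$.

### Previous results

Dyatlov [Dy, Theorem 2] continues $R(\lambda)$ on an anisotropic Sobolev space $H^a\subset H^{\mathfrak m}\subset H^{-b}$ to the half-plane $\operatorname{Re}\lambda>\omega_D:=\max(r_u(-b),r_s(a))$. His numbers $r_u,r_s$ are uniform growth rates of subadditive cocycles, so by [Sc]
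$$\omega_D=\sup_\mu\big\{\Lambda_\mu-\min(a\chi^u_\mu,b\chi^s_\mu)\big\},\qquad \Lambda_\mu:=\kappa_\mu+\tfrac12(J^u_\mu-J^s_\mu).$$
Adam and Baladi [AB] obtained the $L^p$ analogue for scalar operators, allowing finite smoothness. Guedes Bonthonneau and Lefeuvre [GBL] obtained a Hölder–Zygmund threshold for bundles. None of these thresholds involves entropy.

For hyperbolic *diffeomorphisms* and *Hölder* observables, Baladi and Tsujii [BT2] proved a better, variational bound on the essential spectral radius, matching a formula of Kitaev [Ki]. They wrote that they believe it is optimal, in view of the exact formula of Gundlach and Latushkin for expanding maps [GL]. Adam and Baladi proposed the flow version without proof [AB, Introduction, remark (b)]. I have not found a proof of either statement in the literature.

### New results

For $1<p<\infty$ let $H^a_p$ be the $L^p$ Sobolev space of sections of $\mathcal E$, so that $H^a_2=H^a$. Let $H^a_\infty$ be the closure of $C^\infty$ in the Hölder–Zygmund space $C^a$. Fix
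$$a,b>0,\qquad 1<p,q\le\infty,\qquad \tfrac1r:=1-\tfrac1p-\tfrac1q\ge0,$$
and put $\mathcal H_+=H^a_p$ and $\mathcal H_-=(H^b_q)^*$. Define
$$\Phi_\mu=\kappa_\mu+h_\mu-J^s_\mu,\qquad \alpha_\mu=\frac{J^u_\mu-h_\mu}{p}-a\chi^u_\mu,\qquad \beta_\mu=\frac{J^s_\mu-h_\mu}{q}-b\chi^s_\mu,$$
$$\boxed{\ \omega=\sup_\mu\big\{\Phi_\mu+\max(\alpha_\mu,\ \beta_\mu,\ \alpha_\mu+\beta_\mu)\big\}.\ }$$
The number $\omega$ is continuous in $(a,b)$, and the supremum is attained (Lemma 4).

**Theorem 1.**

1. The family $R(\lambda):\mathcal H_+\to\mathcal H_-$ is meromorphic, with poles of finite rank, in $\operatorname{Re}\lambda>\omega$.
2. The same holds for $R(\lambda):\mathcal B\to\mathcal B$, for some Banach space $\mathcal B$ with continuous inclusions $\mathcal H_+\subset\mathcal B\subset\mathcal H_-$. Smooth sections are dense in $\mathcal B$, and $U_t$ is a strongly continuous group on it. If $q=2$, then $\mathcal B$ is a Hilbert space.

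Define $\bar\alpha_\mu,\bar\beta_\mu$ and $\underline\omega\le\omega$ by the same formulas, with $\bar\chi^u_\mu,\bar\chi^s_\mu$ in place of $\chi^u_\mu,\chi^s_\mu$.

**Theorem 2.** The family $R(\lambda):\mathcal H_+\to\mathcal H_-$ is not meromorphic in any half-plane $\operatorname{Re}\lambda>\omega'$ with $\omega'<\underline\omega$. If $\underline\omega=\omega$, it does not continue meromorphically across any point of the line $\operatorname{Re}\lambda=\omega$.

The equality $\underline\omega=\omega$ holds for every lift when $d=3$, and also when the flow is conformal on $E_u$ and on $E_s$. In these cases no space between $\mathcal H_+$ and $\mathcal H_-$ can improve on Theorem 1.

**Comparison with Dyatlov's theorem.** For $p=q=2$ the formula reads
$$\omega=\max_\mu\Big\{\Lambda_\mu-\min\Big(a\chi^u_\mu+\frac{J^s_\mu-h_\mu}2,\ \ b\chi^s_\mu+\frac{J^u_\mu-h_\mu}2,\ \ a\chi^u_\mu+b\chi^s_\mu\Big)\Big\}.$$
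Ruelle's inequality $h_\mu\le\min(J^u_\mu,J^s_\mu)$ gives $\omega\le\omega_D$. The inequality is strict unless a measure that attains $\omega_D$ satisfies Pesin's entropy formula for the flow or for its inverse.

For example, take the geodesic flow of a negatively curved surface, with $\mathbf X=X$ and $a=b$. Let $\Pr$ denote topological pressure, $j^u$ the unstable expansion rate, and $\chi_{\min}=\min_\mu\chi^u_\mu$. Then
$$\omega_D=-a\chi_{\min},\qquad \omega=\max\big\{\tfrac12\Pr(-(1+2a)j^u),\ -2a\chi_{\min}\big\}.$$
Here $\omega<\omega_D$ *whenever the curvature is not constant*. Indeed, equality forces the Liouville measure to have entropy and exponent $\chi_{\min}$. Then $\Pr(-sj^u)=(1-s)\chi_{\min}$ for $s\ge1$, and by analyticity also for $s=0$. So the Liouville measure has maximal entropy, and the curvature is constant by [Ka2].

**Hölder observables.** For $p=q=\infty$ we get
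$$\omega=\max_\mu\big\{h_\mu+\kappa_\mu-J^s_\mu-\min(a\chi^u_\mu,b\chi^s_\mu)\big\}.$$
This is the flow version of the Kitaev–Baladi–Tsujii bound. Theorem 2 also confirms the optimality expected in [BT2] for smooth Anosov maps of surfaces with nonvanishing smooth weights.

**Corollary 3.** Let $T$ be a $C^\infty$ Anosov diffeomorphism of a closed surface, with exponents $\chi^-_\mu<0<\chi^+_\mu$. Let $\mathcal Lu=\gamma\cdot u\circ T$, where $\gamma$ is smooth and nowhere zero. Suppose $\mathcal L$ is bounded on a Banach space $\mathcal B$ with continuous inclusions $H^a_\infty\subset\mathcal B\subset(H^b_\infty)^*$. Then
$$\log r_{\rm ess}(\mathcal L|_{\mathcal B})\ \ge\ \sup_\mu\Big\{h_\mu+\int\log|\gamma|\,d\mu-\chi^+_\mu+\max(a\chi^-_\mu,-b\chi^+_\mu)\Big\}.$$

The right side is the logarithm of the upper bound in [BT2, Theorem 1.1]. By continuity in $(a,b)$, that bound is therefore an equality in this setting.

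**Scope.** The space in Theorem 1(2) is built from the resolvent. It is not $H^{\mathfrak m}$, nor the particular space suggested in [AB]. As in [Dy], the estimates are only locally uniform in $\lambda$. When $\underline\omega<\omega$, I show only that the optimal threshold lies in $[\underline\omega,\omega]$.

**Method.** The threshold $\omega_D$ measures growth at infinitely high frequency. We instead count the volume occupied by each type of orbit, and we pay for concentration on small sets with the regularity of the observables. The use of dyadic decompositions and thermodynamic sums goes back to [BT1, BT2]. Integration by parts along invariant leaves is used as in [We]. Dyatlov's theorem enters as a black box, at very high regularity.

## 2. Preliminaries

For a function $\psi$ put
$$S_t\psi=\int_0^t\psi\circ\varphi^s\,ds,\qquad S_t^-\psi=(S_t\psi)\circ\varphi^{-t}.$$
Let $D=\operatorname{div}X$. Let $j^u,j^s$ be the Hölder functions with $|\det d\varphi^t|_{E_u}|=e^{S_tj^u}$ and $|\det d\varphi^t|_{E_s}|=e^{-S_tj^s}$. Then $S_tD=S_t(j^u-j^s)+O(1)$. We write $p',q'$ for conjugate exponents.

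**Symmetry.** The adjoint $\mathbf X^*$ is a lift of $-X$, and its resolvent at $\bar\lambda$ is $R(\lambda)^*$. Since $U_t^*g=e^{S_tD}(\mathscr T^t)^*\,g\circ\varphi^t$, its top exponent is $\kappa_\mu+J^u_\mu-J^s_\mu$. So passing to $\mathbf X^*$ and exchanging $(a,p)$ with $(b,q)$ preserves $\Phi_\mu$ and exchanges $\alpha_\mu$ with $\beta_\mu$.

### 2.1. Dynamics

We use the following standard facts; see [FH] for background.

* **Bounded distortion.** For Hölder $\psi$, the oscillation of $S^-_t\psi$ is bounded, uniformly in $t\geq0$, on local weak unstable leaves and on images under $\varphi^t$ of local stable leaves. The time-reversed statement also holds.
* **Absolute continuity.** In foliation boxes of the strong and weak foliations, volume disintegrates along the plaques with densities bounded above and below. For the strong foliations, the plaques and the densities are smooth, with uniform bounds on all leafwise derivatives ([Ll, Theorem 2]; see also [We] and [LP, §2.1]).
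* **Pressure.** We have $\Pr(\psi)=\sup_\mu(h_\mu+\int\psi\,d\mu)$, and $\mu\mapsto h_\mu$ is affine and upper semicontinuous.

Fix a small $\varepsilon_0>0$. For Hölder $\psi$ and $\sigma>\Pr(\psi-j^s)$ we have, uniformly in $x$ and $t\ge0$,
$$\int_{W^s_{\varepsilon_0}(x)}e^{S_t^-\psi}\le Ce^{\sigma t},\qquad \int_Me^{S_t^-\psi}\le Ce^{\sigma t}.\tag{1}$$
To see this, take a maximal $\varepsilon_0$-separated subset of $\varphi^{-t}W^s_{\varepsilon_0}(x)$ in the leaf metric, and let $Y$ be its image under $\varphi^t$. By bounded distortion, the first integral is at most $C\sum_{y\in Y}e^{S_t^-(\psi-j^s)(y)}$. The backward orbits of two points of $Y$ have leaf distance in $[\varepsilon_0,2\varepsilon_0]$ at some time, so $Y$ is $(t,\varepsilon_0/2)$-separated for the reversed flow. The definition of pressure gives the first bound, and absolute continuity gives the second.

Next let $c_t$ be a continuous subadditive cocycle. Cut $[0,t]$ at the times $s+kT$ and average over $s\in[0,T]$. This gives
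$$c_t\le S_t(c_T/T)+C_T.\tag{2}$$
Along $T=2^n$, the integrals $\int c_T/T\,d\mu$ decrease to the mean growth rate of $c_t$.

**Lemma 4.** The supremum defining $\omega$ is attained. For each $\omega_1>\omega$ there are smooth functions $v$ and $\ell^u,\ell^s\ge\theta>0$ such that, for $t\ge0$,
$$\|\mathscr T^t\|\le Ce^{S_tv},\qquad \|(d\varphi^t|_{E_u})^{-1}\|\le Ce^{-S_t\ell^u},\qquad \|d\varphi^t|_{E_s}\|\le Ce^{-S_t\ell^s}.\tag{3}$$
They can be chosen so that the supremum defining $\omega$ stays below $\omega_1$ when $\kappa_\mu,\chi^u_\mu,\chi^s_\mu$ are replaced by the $\mu$-averages of $v,\ell^u,\ell^s$.

*Proof.* Apply (2), with $T=2^n$, to the logarithms of the three norms. Each of $\Phi+\alpha$, $\Phi+\beta$, $\Phi+\alpha+\beta$ then becomes a decreasing limit of affine functionals on the compact set of invariant measures. These functionals are upper semicontinuous, because the coefficients of $h_\mu$ are $1/p'$, $1/q'$ and $1/r$, which are nonnegative. Hence their maxima decrease to the maximum of the limit, and that maximum is attained at an ergodic measure. Take $n$ large and approximate each $c_T/T$ uniformly from above by a smooth function. ∎

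Write $\nabla_u$ for differentiation along unstable leaves, and put $|f|_m=\sum_{i\le m}|\nabla_u^if|$ pointwise.

**Lemma 5.** Assume (3). For smooth $\psi$, the unstable derivatives of $S_t^-\psi$ of positive order are bounded uniformly in $t\ge0$. Moreover
$$|U_tf|_m\le C_m\,e^{S^-_tv}\sum_{i\le m}e^{-iS_t^-\ell^u}\,|\nabla_u^if|\circ\varphi^{-t}.$$

*Proof.* It suffices to treat integer times. Fix $y$. In leaf charts along its orbit, write $\varphi^{-n}$ as $G_n=F_n\circ\dots\circ F_1$, and put $L_n=e^{-S_n^-\ell^u(y)}\le e^{-\theta n}$.

We claim that $|\partial^mG_n|\le C_mL_n$ at $y$ for all $m\ge1$. For $m=1$ this is (3). For $m\ge2$, induction gives $\partial^mG_n=dF_n\,\partial^mG_{n-1}+O(L_n^2)$. Therefore
$$|\partial^mG_n|\le C\sum_{k\le n}(L_n/L_k)L_k^2\le CL_n,$$
which proves the claim. The assertion about $S_t^-\psi$ follows by integration in time.

Now write $\mathscr T^n\circ\varphi^{-n}$ as the product of the factors $\mathscr T^1\circ\varphi^{-k}$, $1\le k\le n$, and differentiate $m$ times. If the $k$-th factor is differentiated, it contributes $O(e^{-\theta k})$. The other factors form at most $m+1$ blocks, each bounded by (3). Summing over the positions of the derivatives gives the bound $C_me^{S_n^-v}$. The chain and product rules finish the proof. ∎

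### 2.2. Microlocal tools

We use the standard pseudodifferential calculus [Zw], [DZ2, Appendix E]. Take a dyadic partition $1=\sum_{j\ge0}\Delta_j^2$, where $\Delta_j$ is a real function of $\nabla^*\nabla$ localizing to frequencies comparable to $2^j$. Put
$$\|f\|_{a,p}=\sum_j2^{ja}\|\Delta_jf\|_{L^p}.$$
Operators in $\Psi^0$ are bounded for this Besov norm.

Define the open cones
$$\mathcal I=\{\xi:\xi|_{E_u}\ne0\},\qquad \mathcal O=\{\xi:\xi|_{E_s}\neq0\},\qquad \mathcal N=\{\xi:\xi(X)\ne0\}.$$
The complement of $\mathcal O\cup\mathcal N$ is $E_s^*=(\mathbb RX\oplus E_s)^\perp$, and $E_s^*\setminus0\subset\mathcal I$.

Call a compactly microlocalized semiclassical operator $P=P_\hbar$ *incoming* if $\operatorname{WF}_\hbar(P)\subset\mathcal I$, and *outgoing* if $\operatorname{WF}_\hbar(P)\subset\mathcal O$. For instance, let $A\in\Psi^0$ have $\operatorname{WF}(A)\subset\mathcal I$. Then $\Delta_jA$ and $[\mathbf X,\sum_{i<j}\Delta_i^2]A$ are incoming, with $\hbar=2^{-j}$.

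Let $K$ be the integral operator with kernel
$$k(x,y)=\hbar^{-d}\big(1+\operatorname{dist}(x,y)/\hbar\big)^{-d-1}.$$
It is bounded on every $L^s$ uniformly in $\hbar$, and the kernel of $K^2$ is at most $Ck$.

**Lemma 6.** If $P$ is incoming, then $|Pf|\le C_m\hbar^mK(|f|_m)$ for all $m\ge0$.

*Proof.* Smoothing errors of size $O(\hbar^\infty)$ are harmless, since $k\ge c\hbar$. Up to such errors, the kernel of $P$ is a finite sum of terms
$$\hbar^{-d}\int e^{i(x-y)\cdot\xi/\hbar}\sigma(x,y,\xi;\hbar)\,d\xi.$$
Here $\sigma$ is bounded in $C_c^\infty$, and on its support $y$ lies in one foliation box and $\xi|_{E_u(y)}$ is bounded away from zero.

Disintegrate $dy$ along unstable plaques and integrate by parts $m$ times on each plaque. This produces a factor $\hbar^m$, unstable derivatives of $f$ of order at most $m$, and new amplitudes. These amplitudes are compactly supported in $\xi$, and all their $\xi$-derivatives are bounded. So their $\xi$-integrals, with the factor $\hbar^{-d}$, are $O(k(x,y))$. ∎

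**Lemma 7.** Let $\lambda$ range over a compact set without resonances, and let $N$ be large enough.

(a) If $A_0\in\Psi^0$ is elliptic on $E_s^*\setminus0$, then for smooth $w$
$$\|R(\lambda)w\|_{H^{-N}}\le C\big(\|w\|_{H^{-N}}+\|A_0w\|_{H^N}\big).$$

(b) If $A\in\Psi^0$ and $\operatorname{WF}(A)\subset\mathcal I$, then there is $\tilde A\in\Psi^0$ with $\operatorname{WF}(\tilde A)\subset\mathcal I$ such that for smooth $w$
$$\|R(\lambda)w\|_{H^{-N}}+\|AR(\lambda)w\|_{H^N}\le C\big(\|w\|_{H^{-N}}+\|\tilde Aw\|_{H^N}\big).$$

*Proof.* Let $\mathfrak m:T^*M\setminus0\to[-N,N]$ be smooth, homogeneous of degree zero and nonincreasing along the lifted flow. Suppose it equals $N$ near $E_s^*$ and $-N$ near $E_u^*=(\mathbb RX\oplus E_u)^\perp$. By [Dy, Theorem 2], $R(\lambda)$ is uniformly bounded on $H^{\mathfrak m}$ when $N$ is large. This space lies between $H^N$ and $H^{-N}$, and it agrees microlocally with $H^{\pm N}$ on open cones where $\mathfrak m=\pm N$.

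By [Dy, §3.2.2] we may take $\mathfrak m=-N$ outside an arbitrarily small conic neighbourhood of $E_s^*$. This gives (a).

Directions in $\mathcal I$ converge to $E_s^*$ in backward time, locally uniformly, and the complement of $\mathcal I$ is invariant. Composing $\mathfrak m$ with the lifted flow at a large negative time therefore gives an admissible weight that equals $N$ near $\operatorname{WF}(A)$ and $-N$ near the complement of $\mathcal I$. This gives (b). ∎

## 3. The high-frequency estimate

Fix $\omega_1>\omega$ and the functions of Lemma 4. The entropy gain comes from the following stopping-time lemma.

**Lemma 8.** Let $\psi$ be smooth, $\gamma\ge0$ and $\sigma>\Pr(\psi-j^s)$. For $0<\hbar\le1$ and $t\ge0$,
$$K\big(e^{S_t^-\psi}\big)\le C\hbar^{-\gamma}\sum_{n=0}^{\lfloor t\rfloor}e^{\sigma(t-n)}K\big(e^{S_n^-(\psi-\gamma\ell^s)}\big).$$

*Proof.* The set where $S^-_{\lfloor t\rfloor}\ell^s\le\log(1/\hbar)$ contributes at most a constant times the last term. Its complement is covered by the sets
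$$Y_n=\big\{|S_n^-\ell^s-\log(1/\hbar)|\le\|\ell^s\|_\infty\big\},\qquad 0\le n\le t.$$

Let $\mathcal A_nF(y)$ be the average of $F$ over the stable disc $\Gamma_n(y)=\varphi^nW^s_{\varepsilon_0}(\varphi^{-n}y)$. The relation $y'\in\Gamma_n(y)$ is symmetric, and when it holds the two discs have comparable volume. Fubini's theorem on plaques and absolute continuity give
$$\int_MF\le C\int_M\mathcal A_nF\qquad\text{for }F\ge0.$$

Apply this to $F=k(x,\cdot)\mathbf 1_{Y_n}e^{S_t^-\psi}$. If $\Gamma_n(y)$ meets $Y_n$, bounded distortion gives $e^{-S_n^-\ell^s(y)}\asymp\hbar$. The disc then has diameter $O(\hbar)$ by (3), so $k(x,\cdot)\le Ck(x,y)$ on it. Also $S^-_t\psi=S^-_n\psi+(S^-_{t-n}\psi)\circ\varphi^{-n}$, so bounded distortion and (1) give
$$\mathcal A_n\big(e^{S_t^-\psi}\big)(y)\le Ce^{S_n^-\psi(y)}e^{\sigma(t-n)}.$$
Hence, for every $y$,
$$\mathcal A_nF(y)\le Ck(x,y)\,\hbar^{-\gamma}e^{S_n^-(\psi-\gamma\ell^s)(y)}e^{\sigma(t-n)}.$$
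Integrate in $y$ and sum over $n$. ∎

**Proposition 9.** Let $P$ be incoming, $P'$ outgoing, and $C_1>0$. For $0\le t,t'\le C_1\log(1/\hbar)$ and smooth $f,g$,
$$\|PU_tf\|_{L^{q'}}\le C\hbar^{a-b}e^{\omega_1t}\|f\|_{a,p},\qquad \|P'U_{t'}^*g\|_{L^{p'}}\le C\hbar^{b-a}e^{\omega_1t'}\|g\|_{b,q},$$
$$\int_M|PU_tf|\,|P'U^*_{t'}g|\le Ce^{\omega_1(t+t')}\|f\|_{a,p}\|g\|_{b,q}.$$

*Proof.* **Step 1: a pointwise bound.** Fix an integer $m\ge a+aC_1\|\ell^u\|_\infty$. Put
$$f_j=\Delta_j^2f,\qquad F_j=\sum_{i\le m}2^{-ji}|\nabla^if_j|,\qquad F=\sum_j2^{ja}F_j.$$
Bernstein's inequality gives $\|F\|_{L^p}\le C\|f\|_{a,p}$. Let $s_j=\hbar\,2^je^{-S_t^-\ell^u}$. Our choice of $m$ ensures that $\hbar^m\le s_j^a$.

Fix a smooth function $\zeta:\mathbb R\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[4,\infty)$. By Lemma 5, $\zeta(s_j)$ has uniformly bounded unstable derivatives, and
$$\hbar^m|\zeta(s_j)U_tf_j|_m\le C\,\mathbf 1_{s_j\le4}\,(\hbar+s_j)^me^{S_t^-v}F_j\circ\varphi^{-t}\le Cs_j^ae^{S_t^-v}F_j\circ\varphi^{-t}.$$
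The last expression also bounds $|(1-\zeta(s_j))U_tf_j|$. Apply Lemma 6 to these two pieces, with orders $m$ and $0$ respectively, and sum over $j$. We obtain
$$|PU_tf|\le C\hbar^aK\big(e^{S_t^-\psi}\tilde F\big),\qquad \psi:=v-a\ell^u+D/p,\qquad \tilde F:=e^{-S_t^-D/p}F\circ\varphi^{-t}.\tag{4}$$
A change of variables shows that $\|\tilde F\|_{L^p}=\|F\|_{L^p}$.

**Step 2: the weight.** Make the replacements of Lemma 4 in $\Phi,\alpha,\beta$. Direct calculation then gives
$$\Phi_\mu+\alpha_\mu=\int\psi\,d\mu+\frac{h_\mu-J^s_\mu}{p'},\qquad \Phi_\mu+\alpha_\mu+\beta_\mu=\int(\psi-b\ell^s)\,d\mu+\frac{h_\mu-J^s_\mu}{r}.\tag{5}$$
The first identity shows that $\Pr(p'\psi-j^s)<p'\omega_1$. Apply Lemma 8 to $p'\psi$, with $\gamma=p'b$ and $\sigma=p'\omega_1$. This yields
$$K\big(e^{p'S_t^-\psi}\big)\le C\hbar^{-p'b}K(Z_t^{p'}),\qquad Z_t:=\sum_{n=0}^{\lfloor t\rfloor}e^{\omega_1(t-n)}e^{S_n^-(\psi-b\ell^s)}.$$

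The second identity in (5), together with (1), gives $\|e^{S_n^-(\psi-b\ell^s)}\|_{L^r}\le Ce^{\omega_2n}$ for some $\omega_2<\omega_1$. When $r=\infty$, use instead that the maximal growth rate of a Birkhoff integral is its largest invariant average. In both cases
$$\|Z_t\|_{L^r}\le Ce^{\omega_1t}.$$

For $G\geq0$ put $\mathcal M_sG=(K(G^s))^{1/s}$ and $\mathcal M_\infty G=\sup G$. Then $\|\mathcal M_sG\|_{L^s}\le C\|G\|_{L^s}$. Hölder's inequality in (4), together with $p'\le r$, gives
$$|PU_tf|\le C\hbar^{a-b}\,\mathcal M_rZ_t\cdot\mathcal M_p\tilde F.\tag{6}$$
By symmetry,
$$|P'U_{t'}^*g|\le C\hbar^{b-a}\,\mathcal M_rZ^*_{t'}\cdot\mathcal M_q\tilde G,\tag{7}$$
where $\|\tilde G\|_{L^q}\le C\|g\|_{b,q}$ and $\|Z^*_{t'}\|_{L^r}\le Ce^{\omega_1t'}$. Since $1/q'=1/r+1/p$ and $1/p'=1/r+1/q$, the first two estimates follow.

**Step 3: past and future decouple.** By (6), (7) and Hölder's inequality, it remains to prove
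$$\|\mathcal M_rZ_t\cdot\mathcal M_rZ^*_{t'}\|_{L^r}\le C\|Z_t\|_{L^r}\|Z^*_{t'}\|_{L^r}.$$
This is trivial for $r=\infty$. For $r<\infty$, the $r$-th power of the left side is at most
$$C\iint k(y,y')\,Z_t(y)^rZ^*_{t'}(y')^r\,dy\,dy'.$$
Away from a fixed neighbourhood of the diagonal, $k$ is bounded. So we may assume that $y$ and $y'$ lie in one small coordinate box.

Disintegrate $dy$ along weak unstable plaques $W$, and $dy'$ along stable plaques $W'$. By bounded distortion, $Z_t$ is constant on each $W$ up to a uniform factor, and the same holds for $Z^*_{t'}$ on each $W'$. The plaques have complementary dimensions and are uniformly transverse. Hence $(y,y')\mapsto y-y'$ is uniformly bi-Lipschitz on $W\times W'$, and $\int_W\int_{W'}k\le C$. Integrating over the two families of plaques proves the claim. ∎

## 4. Proof of Theorem 1

Let $\lambda$ range over a compact subset of $\{\operatorname{Re}\lambda>\omega_1\}$ without resonances. Let $L\ge2$, and let $f,g$ be smooth sections with
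$$\|f\|_{a,p}\le1,\qquad\|g\|_{b,q}\le1,\qquad \|f\|_{C^m}+\|g\|_{C^m}\le C_mL^{m+d}\quad(m\ge0),\tag{8}$$
for a fixed sequence $C_m$. In this section $x\lesssim y$ means that $x\le C_\varepsilon L^\varepsilon y$ for every $\varepsilon>0$.

**Proposition 10.** Under (8), $|\langle R(\lambda)f,g\rangle|\lesssim1$.

*Proof.* Put $u=R(\lambda)f$ and $u^*=R(\lambda)^*g$. Let $P$ be incoming and $P'$ outgoing.

**Step 1: high frequencies.** Apply Lemma 7(b) with $A=1$ microlocally near $\operatorname{WF}_\hbar(P)$. For all large $N$ it gives
$$\|PR(\lambda)w\|_{L^\infty}\le C_N\hbar^{N-d}\big(\|w\|_{H^{-N}}+\|\tilde Aw\|_{H^N}\big).\tag{9}$$
Taking $w=f$, and using (8) and symmetry, we get
$$\|Pu\|_{L^\infty}+\|P'u^*\|_{L^\infty}=O(\hbar^\infty)\qquad\text{for }\hbar\le L^{-2}.\tag{10}$$

Now let $T=\theta^{-1}\log L$. By analytic continuation,
$$u=\int_0^Te^{-\lambda t}U_tf\,dt+e^{-\lambda T}R(\lambda)U_Tf.$$
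Lemma 5 and (8) give $|U_Tf|_m\le C_mL^{C_0}$, where $C_0$ does not depend on $m$. Lemma 6, applied to $\Delta_j\tilde A$, then gives $\|\tilde AU_Tf\|_{H^N}\le C_NL^{C_0}$.

Fix $\delta>0$ and suppose $\hbar\le L^{-\delta}$. By (9), the term $e^{-\lambda T}PR(\lambda)U_Tf$ is $O(\hbar^\infty)$ in $L^\infty$. Since $T\le(\theta\delta)^{-1}\log(1/\hbar)$, Proposition 9 applies to the integral. The same reasoning applies to $u^*$. Because $\operatorname{Re}\lambda>\omega_1$, we obtain
$$\|Pu\|_{L^{q'}}\le C_\delta\hbar^{a-b},\qquad\|P'u^*\|_{L^{p'}}\le C_\delta\hbar^{b-a},\qquad\int|Pu|\,|P'u^*|\le C_\delta.\tag{11}$$

**Step 2: low frequencies.** Fix $A\in\Psi^0$ with $\operatorname{WF}(A)\subset\mathcal I$ and $\operatorname{WF}(1-A)\cap E_s^*=\emptyset$. Fix $A_0\in\Psi^0$ elliptic on $E_s^*\setminus0$, with wavefront set disjoint from $\operatorname{WF}(1-A)$. Fix $N>a+b+2d$ large enough for Lemma 7.

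Let $j_0$ be the least integer with $2^{j_0}\ge L^\delta$. Put $\Pi=\sum_{j<j_0}\Delta_j^2$ and $z=(1-\Pi)Au$. The section $z$ is smooth by Lemma 7(b). By (11) and Bernstein's inequality,
$$\|z\|_{H^{-N}}\le C\sum_{j\ge j_0}2^{j(d-N)}\|\Delta_jAu\|_{L^1}\le C_\delta.$$
We have $u=z+R(\lambda)w$, where
$$w=f-(\mathbf X+\lambda)z=(1-A)f+\Pi Af+[\mathbf X,\Pi]Au-(1-\Pi)[\mathbf X,A]u.$$
We estimate the four terms in the norm $\|\cdot\|_{H^{-N}}+\|A_0\,\cdot\|_{H^N}$.

* The first is $O(1)$, since $A_0(1-A)$ is smoothing.
* The second is $O(2^{2Nj_0})$.
* The third is $O_\delta(2^{2Nj_0})$. This follows from (11), with $\hbar=2^{-j_0}$, and Bernstein's inequality.
* The fourth is $O_\delta(1)$ in $H^{-N}$, by the argument used for $z$. Moreover $A_0\Delta_j^2[\mathbf X,A]$ is smoothing, with norms decaying faster than any power of $2^{-j}$. Since $j\geq j_0$, the crude bound $\|u\|_{H^{-N}}\le CL^{N+d}$ from Lemma 7 controls the other part of the norm.

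Lemma 7(a) now gives $\|u\|_{H^{-N}}\le C_\delta L^{2N\delta}$. The exponent $N$ does not depend on $\delta$. Together with symmetry, this proves
$$\|u\|_{H^{-N}}+\|u^*\|_{H^{-N}}\lesssim1.\tag{12}$$

For $\hbar\ge L^{-\delta}$ we can use $\|Pu\|_{L^\infty}\le C\hbar^{-N-d}\|u\|_{H^{-N}}$ and its analogue for $u^*$. As $\delta$ is arbitrary, (11) and (12) give, for all $0<\hbar\le1$,
$$\|Pu\|_{L^{q'}}\lesssim\hbar^{a-b},\qquad\|P'u^*\|_{L^{p'}}\lesssim\hbar^{b-a},\qquad\int|Pu|\,|P'u^*|\lesssim1.\tag{13}$$

**Step 3: the pairing.** The section $w_1=(1-A)f-[\mathbf X,A]u$ is smooth, and $u=Au+R(\lambda)w_1$.

Since $\operatorname{WF}(1-A)\subset\mathcal O\cup\mathcal N$, there is a microlocal partition $1=B_0+B_1+B_2$ with
$$\operatorname{WF}(B_0)\cap\operatorname{WF}(1-A)=\emptyset,\qquad \operatorname{WF}(B_1)\subset\mathcal O,\qquad \operatorname{WF}(B_2)\subset\mathcal N.$$
Thus
$$\langle u,g\rangle=\langle Au,g\rangle+\sum_{i=0}^2\langle w_1,B_iu^*\rangle.$$
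The $B_0$ term is $\lesssim1$ by (12), because $B_0^*(1-A)$ and $B_0^*[\mathbf X,A]$ are smoothing. In the other terms we insert $1=\sum\Delta_j^2$ and use (13).

First, $|\langle Au,g\rangle|\lesssim\sum_j2^{j(b-a)}2^{-jb}\lesssim1$.

Next, $\mathbf X^*+\bar\lambda$ is elliptic on $\mathcal N$. So $B_2u^*=B_3g+B_4u^*$, with $B_3\in\Psi^{-1}$ and $B_4$ smoothing, and hence $\|\Delta_jB_2u^*\|_{L^q}\lesssim2^{-jb}$. Since $q'\le p$, we also have $\|\Delta_jw_1\|_{L^{q'}}\lesssim2^{j(b-a)}$. So the $B_2$ term is $\lesssim1$.

Finally,
$$|\langle w_1,B_1u^*\rangle|\lesssim\sum_j2^{-ja}2^{j(a-b)}+\sum_j\int|\Delta_j[\mathbf X,A]u|\,|\Delta_jB_1u^*|.$$
In the last sum, each of the $O(\log L)$ terms with $2^j\le L^2$ is $\lesssim1$. The remaining terms have bounded sum by (10). ∎

**Proof of Theorem 1(1).** Take a compact subset of $\{\operatorname{Re}\lambda>\omega\}$ without resonances. By continuity of $\omega$, Proposition 10 applies on it with $(a-\varepsilon,b-\varepsilon)$ in place of $(a,b)$, for some $\varepsilon>0$.

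Let $f,g$ be smooth. We have $\|\Delta_j^2f\|_{a-\varepsilon,p}\le C2^{-\varepsilon j}\|f\|_{H^a_p}$, and similarly for $g$. After division by these bounds, $\Delta_j^2f$ and $\Delta_k^2g$ satisfy (8) with $L=2^{j+k+1}$. Therefore
$$|\langle R(\lambda)\Delta_j^2f,\Delta_k^2g\rangle|\le C2^{-\varepsilon(j+k)/2}\|f\|_{H^a_p}\|g\|_{H^b_q}.$$
Summing over $j$ and $k$ shows that $R(\lambda):\mathcal H_+\to\mathcal H_-$ is locally bounded away from the resonances.

Its matrix elements on smooth sections are holomorphic, and smooth sections are dense. So it is holomorphic there. At a resonance, its Laurent coefficients agree on $C^\infty$ with those of $R(\lambda):C^\infty\to\mathcal D'$. By density, the singularity is a pole of finite rank. ∎

**Proof of Theorem 1(2).** Let $\Omega$ be the half-plane $\operatorname{Re}z>\omega$ with the resonances removed. It is connected. Put
$$\rho(z)=(1+|z|)^{-3}\big(1+\|R(z)\|_{\mathcal H_+\to\mathcal H_-}\big)^{-2}.$$
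For large $\operatorname{Re}z$, the operator $R(z)$ is bounded on both $\mathcal H_+$ and $\mathcal H_-$. Let $\widehat{\mathcal B}$ consist of those $f\in\mathcal H_-$ for which $z\mapsto R(z)f\in\mathcal H_-$ continues holomorphically to $\Omega$ and
$$\|f\|^2_{\widehat{\mathcal B}}:=\|f\|_{\mathcal H_-}^2+\int_\Omega\|R(z)f\|_{\mathcal H_-}^2\,\rho(z)\,d^2z<\infty.$$
By the mean value inequality, this norm controls $R(z)f$ locally uniformly on $\Omega$. So $\widehat{\mathcal B}$ is complete, and it is a Hilbert space when $\mathcal H_-$ is. By part (1) it contains $\mathcal H_+$ continuously. Let $\mathcal B$ be the closure of $\mathcal H_+$ in it.

The operators $U_t$ commute with $R(z)$ and are bounded on $\mathcal H_-$, locally uniformly in $t$. They are therefore bounded on $\widehat{\mathcal B}$ in the same way. They are strongly continuous on $\mathcal H_+$, hence on $\mathcal B$.

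For $f\in\widehat{\mathcal B}$, the identity
$$R(z)R(\lambda)f=\frac{R(z)f-R(\lambda)f}{\lambda-z}$$
continues analytically, first to all $\lambda\in\Omega$ and then to all $z\in\Omega$. Together with Cauchy's estimate near $z=\lambda$, it shows that $R(\lambda)$ is locally bounded on $\widehat{\mathcal B}$. The same identity then shows that $R(\lambda)$ is holomorphic in operator norm.

The operator $R(\lambda)$ preserves $\mathcal B$ for large $\operatorname{Re}\lambda$, hence for all $\lambda\in\Omega$. The poles are treated as in part (1). ∎

## 5. Proof of Theorem 2

Choose $C_*>0$ such that the cocycles of $\mathbf X$ and of $-\mathbf X^*$, which are both lifts of $X$, are $O(e^{C_*t})$ for $t\ge0$. Let $\lambda_0>C_*+1$ be real.

**Proposition 11.** Suppose $R(\lambda):\mathcal H_+\to\mathcal H_-$ is meromorphic near the closed disc $|\lambda-\lambda_0|\le\varrho$, where $\varrho>0$. Then $\omega':=\lambda_0-\varrho\ge\underline\omega$.

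This implies Theorem 2. The first assertion is immediate. For the second, replace $\mathbf X$ by $\mathbf X+i\tau$, which changes no exponent. We may then assume that $R$ continues across the real point $\omega$. For large $\lambda_0$, the closed disc with centre $\lambda_0$ and leftmost point $\omega$ lies in the domain of meromorphy, by Theorem 1. So does a slightly larger disc, and this contradicts Proposition 11.

*Proof of Proposition 11.* Fix an ergodic measure $\mu$ and drop it from the notation, except in $h_\mu$. By symmetry it suffices to prove
$$\omega'\ge\Phi+\bar\alpha\qquad\text{and}\qquad\omega'\ge\Phi+\bar\alpha+\bar\beta.\tag{14}$$

**Step 1: Cauchy's estimate.** Choose a nonzero polynomial $Q$ such that $QR$ is holomorphic near the disc. After increasing $\varrho$ slightly, we may assume $Q(\omega')\neq0$. Cauchy's estimate for the $n$-th Taylor coefficient at $\lambda_0$ gives, for smooth $f,g$,
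$$\Big|\int_0^\infty w_n(s)\langle U_sf,g\rangle\,ds\Big|\le C\varrho^{-n}\|f\|_{H^a_p}\|g\|_{H^b_q},\tag{15}$$
where
$$w_n(s)=e^{-\lambda_0s}\sum_{k\le\deg Q}\frac{(-1)^kQ^{(k)}(\lambda_0)}{k!}\,\frac{s^{n-k}}{(n-k)!}.$$

Let $t$ be a large integer and put $n=\lfloor\varrho t\rfloor$. For $s=t+o(1)$ we have
$$w_n(s)=\big(Q(\omega')+o(1)\big)\frac{t^ne^{-\lambda_0t}}{n!},\qquad \frac{t^ne^{-\lambda_0t}}{n!}\asymp t^{-1/2}\varrho^{-n}e^{-\omega't},\tag{16}$$
the second relation being Stirling's formula. Since $\lambda_0>C_*+1$, we also have
$$\int_0^\infty|w_n(s)|\,e^{C_*|s-t|}\,ds\le Ce^{C_*t}.\tag{17}$$
We will construct $f$ and $g$ whose correlation is concentrated near $s=t$.

**Step 2: choice of orbits.** Fix $\varepsilon>0$ and put $\eta=e^{-3\varepsilon t}$. Below, the constants in $O(\varepsilon)$ depend only on $a,b,d$, and $t$ is large depending on $\varepsilon$.

By (2), there are smooth functions $v$ and $\bar\ell^u,\bar\ell^s>0$ such that, for $s\geq0$,
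$$\|\mathscr T^s\|\le Ce^{S_sv},\qquad\|d\varphi^s\|\le Ce^{S_s\bar\ell^u},\qquad\|(d\varphi^s)^{-1}\|\le Ce^{S_s\bar\ell^s},$$
and whose $\mu$-averages are within $\varepsilon/2$ of $\kappa,\bar\chi^u,\bar\chi^s$. By the ergodic theorems, on a set of $\mu$-measure at least $1/2$ the quantities
$$\log\|\mathscr T^t\|,\quad S_tv,\quad S_t\bar\ell^u,\quad S_t\bar\ell^s,\quad S_tj^u,\quad S_tj^s$$
are within $\varepsilon t$ of $\kappa t,\ \kappa t,\ \bar\chi^ut,\ \bar\chi^st,\ J^ut,\ J^st$ respectively.

By Katok's entropy formula [Ka1], applied to an ergodic time-$t_0$ map, this set contains a $(t,\varepsilon_1)$-separated set with at least $e^{(h_\mu-\varepsilon)t}$ points. Here $\varepsilon_1>0$ does not depend on $t$. At each of these points $x$, choose a unit vector $\mathbf e_x$ at which $\mathscr T^t(x)$ attains its norm.

By the pigeonhole principle, we can pass to a subset $\Sigma$ with $\#\Sigma=e^{(h_\mu+O(\varepsilon))t}$ and the following two properties.

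* All the points $\varphi^tx$, $x\in\Sigma$, lie in one ball $B(y_0,\eta)$.
* In a unitary trivialization near $y_0$, all the vectors $\mathscr T^t(x)\mathbf e_x/\|\mathscr T^t(x)\|$ lie within $1/10$ of one unit vector $\mathbf v_0$.

With the cutoff $\zeta$ of Section 3, put
$$\zeta_x(z)=\prod_{k=0}^t\zeta\big(\operatorname{dist}(\varphi^kz,\varphi^kx)^2/\eta^2\big),\qquad \Theta=\sum_{x\in\Sigma}\zeta_x\circ\varphi^{-t}.$$
The functions $\zeta_x$ have disjoint supports, and $\operatorname{supp}\Theta\subset B(y_0,3\eta)$.

For fixed $c>0$, the Bowen ball $B_t(x,c\eta)$ has volume comparable to $\eta^de^{-S_tj^u(x)}$. This is the volume lemma of [BR]. It follows from absolute continuity and bounded distortion, because the ball lies between two sets of the form
$$\bigcup\big\{W^{ws}_{c'\eta}(z):z\in\varphi^{-t}W^u_{c'\eta}(\varphi^tx)\big\}.$$
Hence, for $x\in\Sigma$,
$$\operatorname{vol}B_t(x,c\eta)=e^{(-J^u+O(\varepsilon))t},\qquad\operatorname{vol}\varphi^tB_t(x,c\eta)=e^{(-J^s+O(\varepsilon))t}.\tag{18}$$

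**Step 3: test sections.** By compactness, there are $\delta_0>0$ and finitely many flow boxes such that, for any $y_0$, one of them contains $\varphi^\sigma B(y_0,\delta_0)$ for all $|\sigma|\le\delta_0$. We can arrange that each box carries a smooth real function $\phi$ with $X\phi=0$ and with $d\phi|_{E_u}$ bounded away from zero. We use the box belonging to $y_0$.

Extend each $\mathbf e_x$ as a constant in a unitary trivialization, and define
$$f=\sum_{x\in\Sigma}\frac{\zeta_x\,e^{i\phi\circ\varphi^t/\eta^2}}{\|\mathscr T^t(x)\|}\,\mathbf e_x,\qquad g=\Theta'e^{i\phi/\eta^2}\mathbf v_0.$$
We use two choices of $\Theta'$:
$$\text{(I)}\ \ \Theta'=\zeta\big(\operatorname{dist}(\cdot,y_0)^2/(9\eta^2)\big),\qquad\qquad\text{(II)}\ \ \Theta'=\Theta.$$

For $z\in\operatorname{supp}\zeta_x$, telescoping the product of time-one cocycles gives
$$\|\mathscr T^t(z)-\mathscr T^t(x)\|\le Ct\eta\,e^{S_tv(x)}=o(\|\mathscr T^t(x)\|).$$
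Consequently
$$U_tf=\Theta\,e^{i\phi/\eta^2}\,\mathbf v,\qquad\text{with } |\mathbf v-\mathbf v_0|\le1/5\text{ on }\operatorname{supp}\Theta.$$

The induction in Lemma 5, now with $L_k=e^{S_k\bar\ell^u}$ and error terms $O(L_k^m)$, gives $|\partial^m\varphi^k|\le C_me^{mS_k\bar\ell^u}$. Likewise $|\partial^m\varphi^{-k}|\le C_me^{mS^-_k\bar\ell^s}$. So each derivative of $f$ costs at most a factor $e^{(\bar\chi^u+O(\varepsilon))t}$. Each derivative of $g$ costs at most $e^{O(\varepsilon)t}$ in case (I), and at most $e^{(\bar\chi^s+O(\varepsilon))t}$ in case (II).

Using (18) and interpolating between integer orders, we get
$$\|f\|_{H^a_p}\le e^{(-\kappa-\bar\alpha+O(\varepsilon))t},\qquad \|g\|_{H^b_q}\le\begin{cases}e^{O(\varepsilon)t}&\text{in case (I)},\\ e^{(-\bar\beta+O(\varepsilon))t}&\text{in case (II)}.\end{cases}\tag{19}$$

**Step 4: times near $t$.** Put
$$c(\sigma)=\langle U_{t+\sigma}f,g\rangle=\int_M e^{i(\phi\circ\varphi^{-\sigma}-\phi)/\eta^2}\,\big\langle U_\sigma(\Theta\mathbf v),\Theta'\mathbf v_0\big\rangle_{\mathcal E}\,dy.$$
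On the support of the integrand, both $y$ and $\varphi^{-\sigma}y$ are within $6\eta$ of $y_0$.

Suppose $|\sigma|\le\delta_0$. Then the phase vanishes, and $c(\sigma)=0$ unless $|\sigma|\le C\eta$. For such $\sigma$, the integrand equals $(\Theta\circ\varphi^{-\sigma})\Theta'\geq0$ times a number within $1/4$ of $1$. If $c_0>0$ is small and $|\sigma|\le c_0\eta$, both cutoffs equal $1$ on $\bigcup_{x\in\Sigma}\varphi^tB_t(x,c_0\eta)$. So (16) and (18) give
$$\Big|\int_{-\delta_0}^{\delta_0}w_n(t+\sigma)\,c(\sigma)\,d\sigma\Big|\ge\varrho^{-n}e^{(-\omega'+h_\mu-J^s-O(\varepsilon))t}.\tag{20}$$

**Step 5: all other times.** Give $E_u$ a continuous adapted norm, for which $\|d\varphi^{-\sigma}|_{E_u}\|\le e^{-\theta'\sigma}$ for all $\sigma\ge0$, with $\theta'>0$. Let $\nu(y)$ be the dual norm of $d\phi|_{E_u(y)}$. It is continuous and bounded below.

Let $\sigma\ge\delta_0$. On the support of the integrand, and for large $t$,
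$$\big\|d(\phi-\phi\circ\varphi^{-\sigma})|_{E_u(y)}\big\|\ge\nu(y)-e^{-\theta'\delta_0}\nu(\varphi^{-\sigma}y)\ge c_1>0.$$
By Lemma 5, all unstable derivatives of $\phi\circ\varphi^{-\sigma}-\phi$ are bounded there. The same lemma gives
$$|\Theta'|_m\le C_m(t/\eta)^m,\qquad |U_\sigma(\Theta\mathbf v)|_m\le C_m(t/\eta)^me^{2\varepsilon t+C_*\sigma}.$$
Integrating by parts $m$ times along unstable plaques, we find
$$|c(\sigma)|\le C_m(t\eta)^me^{2\varepsilon t+C_*|\sigma|}.$$

For $\sigma\le-\delta_0$, write $c(\sigma)=\langle U_tf,U_\sigma^*g\rangle$. The operator $U_\sigma^*$ is the propagator of the lift $-\mathbf X^*$ at the positive time $|\sigma|$, so the same argument gives the same bound.

By (17), the times $|s-t|\ge\delta_0$ therefore contribute $O(e^{-Nt})$ to the integral in (15), for every $N$.

**Conclusion.** Combine (15), (19) and (20), and let $t\to\infty$. In case (I) we obtain
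$$-\omega'+h_\mu-J^s\le-\kappa-\bar\alpha+O(\varepsilon).$$
In case (II) we obtain the same inequality with $-\bar\beta$ added on the right. Letting $\varepsilon\to0$ proves (14). ∎

**Proof of Corollary 3.** Functions $f(x,s)$, $s\in\mathbb R$, that satisfy $f(\cdot,s-1)=\mathcal Lf(\cdot,s)$ are the sections of a line bundle over the suspension of $T^{-1}$. The operator $\mathbf X=\partial_s$ is a lift of the generator of this three-dimensional Anosov flow. For $0\le s\le1$ and large $\operatorname{Re}\lambda$,
$$R(\lambda)f(\cdot,s)=\int_0^se^{-\lambda(s-s')}f(\cdot,s')\,ds'+\mathcal L(e^\lambda-\mathcal L)^{-1}\int_0^1e^{-\lambda(s-s')}f(\cdot,s')\,ds'.$$
Restriction to a slice is bounded in Hölder–Zygmund norms. Hence $R(\lambda):H^a_\infty\to(H^b_\infty)^*$ is meromorphic for $\operatorname{Re}\lambda>\log r_{\rm ess}(\mathcal L|_{\mathcal B})$. Theorem 2 with $p=q=\infty$ gives $\log r_{\rm ess}(\mathcal L|_{\mathcal B})\ge\omega$.

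For this flow $\kappa_\mu=\int\log|\gamma|\,d\mu$, $\chi^u_\mu=-\chi^-_\mu$ and $\chi^s_\mu=J^s_\mu=\chi^+_\mu$. Substituting these into $\omega$ gives the stated formula. ∎

## References

[AB] A. Adam, V. Baladi, *Horocycle averages on closed manifolds and transfer operators*, arXiv:1809.04062.

[BT1] V. Baladi, M. Tsujii, *Anisotropic Hölder and Sobolev spaces for hyperbolic diffeomorphisms*, Ann. Inst. Fourier 57 (2007).

[BT2] V. Baladi, M. Tsujii, *Dynamical determinants and spectrum for hyperbolic diffeomorphisms*, Contemp. Math. 469 (2008); arXiv:math/0606434.

[BR] R. Bowen, D. Ruelle, *The ergodic theory of Axiom A flows*, Invent. Math. 29 (1975).

[BL] O. Butterley, C. Liverani, *Smooth Anosov flows: correlation spectra and stability*, J. Mod. Dyn. 1 (2007).

[Dy] S. Dyatlov, *Pollicott–Ruelle resolvent and Sobolev regularity*, arXiv:2108.06611.

[DZ1] S. Dyatlov, M. Zworski, *Dynamical zeta functions for Anosov flows via microlocal analysis*, Ann. Sci. Éc. Norm. Supér. 49 (2016).

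[DZ2] S. Dyatlov, M. Zworski, *Mathematical Theory of Scattering Resonances*, AMS, 2019.

[FS] F. Faure, J. Sjöstrand, *Upper bound on the density of Ruelle resonances for Anosov flows*, Comm. Math. Phys. 308 (2011).

[FH] T. Fisher, B. Hasselblatt, *Hyperbolic Flows*, EMS, 2019.

[GBL] Y. Guedes Bonthonneau, T. Lefeuvre, *Radial source estimates in Hölder–Zygmund spaces for hyperbolic dynamics*, arXiv:2011.06403.

[GL] V. M. Gundlach, Y. Latushkin, *A sharp formula for the essential spectral radius of the Ruelle transfer operator on smooth and Hölder spaces*, Ergodic Theory Dynam. Systems 23 (2003).

[Ka1] A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS 51 (1980).

[Ka2] A. Katok, *Entropy and closed geodesics*, Ergodic Theory Dynam. Systems 2 (1982).

[Ki] A. Kitaev, *Fredholm determinants for hyperbolic diffeomorphisms of finite smoothness*, Nonlinearity 12 (1999).

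[LP] T. Lefeuvre, R. Potrie, *Propagation of regularity along unstable manifolds*, arXiv:2602.14558.

[Ll] R. de la Llave, *Remarks on Sobolev regularity in Anosov systems*, Ergodic Theory Dynam. Systems 21 (2001).

[Sc] S. Schreiber, *On growth rates of subadditive functions for semiflows*, J. Differential Equations 148 (1998).

[We] T. Weich, *On the support of Pollicott–Ruelle resonant states for Anosov flows*, arXiv:1511.08338.

[Zw] M. Zworski, *Semiclassical Analysis*, AMS, 2012.
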